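\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}

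\begin{document}

\title[Ring class eigenspaces of Selmer groups]{On ring class eigenspaces of Selmer groups of elliptic curves over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a non-isotrivial elliptic curve over a global function field of characteristic $p$, let $\chi$ be a primitive ring class character and let $\ell\ne p$ be any prime. Vigni showed that the $\chi$-eigenspace of the Mordell--Weil group is a line when the $\chi$-component of a Drinfeld--Heegner point is nonzero. We prove that this component is nonzero if and only if the $\chi$-eigenspace of the $\ell$-adic Selmer group is a line. In arbitrary rank we express the exact order of vanishing of the Heegner points in terms of that eigenspace. As a consequence, the full conjecture of Birch and Swinnerton-Dyer holds for every elliptic curve over a global function field whose $\ell^\infty$-Selmer group has corank at most one for a single prime $\ell\neq p$.
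\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be the function field of a smooth, projective, geometrically connected curve $\mathcal C$ over a finite field of characteristic $p$, and let $E_{/F}$ be a non-isotrivial elliptic curve. We start from the situation of \cite{V}, which we call the \emph{Drinfeld setting}. Here $p$ is odd, $E$ has split multiplicative reduction at a place $\infty$ and conductor $\n\infty$, and $A$ is the ring of functions regular away from $\infty$. Moreover, $K/F$ is a quadratic extension with the same constant field, in which $\infty$ is inert and the divisors of $\n$ split.

Fix a parametrization $\pi_E:X_0(\n)\to E$ that sends the cusps to torsion points, and an ideal $\mathcal N$ with $\cO_K/\mathcal N\cong A/\n$. For $\mathfrak d$ prime to $\n$, let $\cO_{\mathfrak d}$ and $H_{\mathfrak d}$ be the order and the ring class field of conductor $\mathfrak d$. The lattices $\cO_{\mathfrak d}\subset(\mathcal N\cap\cO_{\mathfrak d})^{-1}$ define a point of $X_0(\n)$, whose image is the Drinfeld--Heegner point $\alpha_{\mathfrak d}\in E(H_{\mathfrak d})$. Fix $\fc$ prime to $\n$, put $H=H_\fc$, and let $\chi$ be a complex character of $\Gal(H/K)$. Write $\alpha_\chi$ for the projection of $\alpha_\fc$ to the $\chi$-eigenspace $E(H)^\chi$ of $E(H)\otimes\C$. Following \cite{BD1} and extending \cite{Br}, Vigni \cite[Theorem 1.1]{V} proved that
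\[ \alpha_\chi\ne0\quad\Longrightarrow\quad\dim E(H)^\chi=1. \]
In this paper we determine when $\alpha_\chi$ is nonzero, and what takes its place when it vanishes.

Fix a prime $\ell\ne p$ and an isomorphism $\C\cong\bar\Q_\ell$. Let $\Sel^\chi$ be the $\chi$-eigenspace of $\bigl(\varprojlim\Sel_{\ell^n}(E/H)\bigr)\otimes\bar\Q_\ell$, and put
\[ s_\chi=\dim\Sel^\chi,\qquad r_\chi=\ord_{s=1}L(E/K,\chi,s). \]
Then $\dim E(H)^\chi\le s_\chi\le r_\chi$ (cf. \cite{Ta}). We call $\chi$ \emph{primitive} if it has conductor exactly $\fc$ and is trivial on the image of $\Pic(A)$. Other characters may have $\alpha_\chi=0$ for trivial reasons.

\begin{thm}\label{main}
In the Drinfeld setting, let $\chi$ be primitive and let $\ell\ne p$ be any prime. Then
\[ \alpha_\chi\ne0\iff s_\chi=1\iff r_\chi=1. \]
When these conditions hold, $\alpha_\chi$ spans both $E(H)^\chi$ and $\Sel^\chi$.
\end{thm}

The two outer conditions are equivalent by the Gross--Zagier formula of Qiu \cite{Q}, which generalizes \cite{RT} and already implies Vigni's theorem. What is new is that $s_\chi=1$ forces $r_\chi=1$. This is a case of the semisimplicity of Frobenius, and we prove it without any of the hypotheses of the Drinfeld setting. From now on, a \emph{ring class character} is a character of finite order of $\A_K^\times/K^\times\A_F^\times$.

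\begin{thm}\label{converse}
Let $p$ be arbitrary, let $E_{/F}$ be non-isotrivial and let $K/F$ be any separable quadratic extension. Let $\chi$ be any ring class character, factoring through a finite abelian extension $H/K$, and let $\ell\ne p$. If $s_\chi=1$, then $r_\chi=\dim E(H)^\chi=1$.
\end{thm}

To treat higher rank we differentiate the Heegner points. Fix a finite set $S$ of at least two places of $F$, containing $\infty$ and all places where $E$, $K$ or $\chi$ ramifies, and so large that the ring of $S$-integers of $K$ is principal. A \emph{datum of level $n$} is a pair $(\m,\xi)$ such that:
\begin{itemize}
\item $\m$ is a square-free product of places $v\notin S$ that split in $K$ and whose norms satisfy $q_v\equiv1\pmod{\ell^n}$;
\item $\xi:\A_K^\times/K^\times\A_F^\times\to\Z/\ell^n\Z$ is a homomorphism that is unramified outside $\m$ and trivial on $K_v^\times$ for all $v\in S$.
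\end{itemize}
In the Drinfeld setting put
\[ \alpha^{(j)}(\m,\xi)=\sum_{\sigma\in\Gal(H_{\fc\m}/K)}\xi(\sigma)^j\chi(\sigma)^{-1}\,\sigma\alpha_{\fc\m}\ \in\ \bigl(E(H_{\fc\m})/\mathrm{tors}\bigr)\otimes\Z_\ell[\chi]/\ell^n. \]
The \emph{order of vanishing} $\nu_\chi\le\infty$ is the least $j\geq0$ for which these elements do not tend to zero as $n\to\infty$. Explicitly, the condition on $j$ is that for some constant $C$ there are data of arbitrarily large level with $\alpha^{(j)}\not\equiv0\pmod{\ell^C}$. If $\chi^2=1$, a lift of the nontrivial automorphism of $K/F$ acts on $\Sel^\chi$ as an involution; let $s_\chi^\pm$ be the dimensions of its eigenspaces.

\begin{thm}\label{higher}
In the Drinfeld setting, let $\chi$ be primitive and let $\ell\ne p$. Then $\nu_\chi$ is finite, and
\[ s_\chi=2\nu_\chi+1\quad\text{if }\chi^2\ne1,\qquad\qquad \max(s_\chi^+,s_\chi^-)=\nu_\chi+1\quad\text{if }\chi^2=1. \]
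Moreover, $\Sel^\chi$ in the first case, and its larger eigenspace in the second, is spanned by limits of Kummer classes of the points $\alpha^{(\nu_\chi)}(\m,\xi)$.
\end{thm}

The limits are taken in the module $\cH$ of \S\ref{kummer}. For the trivial character, Theorem \ref{converse} leads to

\begin{cor}\label{bsd}
Let $E$ be any elliptic curve over a global function field $F$ of any characteristic $p$. Suppose that $\Sel_{\ell^\infty}(E/F)$ has corank at most one for some $\ell\ne p$. Then the Shafarevich--Tate group of $E_{/F}$ is finite, and the full conjecture of Birch and Swinnerton-Dyer holds for $E_{/F}$.
\end{cor}

This conclusion was known when the \emph{analytic} rank is at most one \cite[Theorem 1.2.2]{Q}. The closest earlier statement about Selmer groups is an announcement of Yun and Zhang (\cite[\S1.3.1]{YZ}, see \cite[\S1.5]{LoW} and compare \cite{LiW}). It says that the Selmer rank is the least number of legs for which a Heegner--Drinfeld class on a moduli space of shtukas is nonzero. It concerns square-free conductor and trivial $\chi$, and assumes an expected description of the cohomology of these spaces. Granting it, the Hodge index theorem gives that case of Theorem \ref{converse}. Our proof is independent of it.

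Over $\Q$, converse theorems are due to Skinner \cite{Sk} and W.~Zhang \cite{Zh}, among others. The preprint \cite{OA} announces one at every prime. It deforms by ring class characters of growing order at auxiliary split primes, and we use deformations of the same kind. Theorem \ref{higher} is modelled on conjectures of Kolyvagin \cite{Ko} and Darmon \cite{Da}. Its proof uses the point of view of derived heights \cite{BD2} and limits along an ultrafilter, as in \cite{Sw}.

The idea is to compare two tensors: the square of the Heegner class, and the adjugate of $1-\varphi$, where $\varphi$ is Frobenius. By the Gross--Zagier formula their traces agree up to an explicit factor. Hence their normalized difference is killed by the derivative of the $L$-function. We then use \v Cebotarev's theorem to find a deformation of $\chi$ along which this derivative has nonzero first variation.

We do not treat $\ell=p$, and we cannot replace $s_\chi$ by $\dim E(H)^\chi$; see Section \ref{final}.

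\medskip
\noindent\emph{Notation and conventions.} Let $k\subset\bar\Q_\ell$ be a sufficiently large finite extension of $\Q_\ell$, with ring of integers $\cO$. We descend $\Sel^\chi$ to $k$ without changing notation. Put $T=T_\ell(E)\otimes\cO$ and $V=T\otimes k$. A \emph{coefficient ring} is a local $\cO$-algebra $B$ that is finite as an $\cO$-module. For a character $\kappa:G_K\to B^\times$, we write $T_\kappa$ for $T\otimes B$ with $\sigma$ acting as $\sigma\otimes\kappa(\sigma)^{-1}$, and similarly $V_\kappa$. We fix a generator of $\Z_\ell(1)$ and write $\langle\,,\rangle$ for the Weil pairing.

Fix $\tau\in G_F\setminus G_K$. For a character or a cochain $c$, put $c^\tau(\sigma)=\tau^{-1}c(\tau\sigma\tau^{-1})$. Ring class characters satisfy $\psi^\tau=\psi^{-1}$, so $\psi$ and $\psi^{-1}$ have the same $L$-function and the same Selmer rank. Let $Y$ be the curve with function field $K$ and let $\F_q$ be its constant field. A bar denotes base change to $\bar\F_q$, and $\varphi$ is the geometric Frobenius. Finally, $\Fr_x$ is an arithmetic Frobenius at $x$, and $a_v$ is the trace of $\Fr_v$ on $T$.

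\section{Galois action on the Tate module of $E$}

\subsection{Igusa's theorem and Kummer theory}\label{kummer}

Let $\Omega$ be the absolute Galois group of the maximal abelian extension of $K\bar\F_q$, and let $\Omega_0$ be the kernel of its action on $T$. Both are normal in $G_F$. The group $\Omega$ is killed by every character of $G_K$, and it fixes the $\ell^n$th roots of all elements of $K$.

By Igusa's theorem (\cite{I}, \cite[3.5.5]{De}), $G_{K\bar\F_q}$ has open image in $SL_2(\Z_\ell)$. So does its closed commutator subgroup $\Omega$. Fix $g\in\Omega$ with no eigenvalue $\pm1$ on $V$, and put
\[ d=\det(g-1)\ne0,\qquad Q(x,y)=\langle x,(g^{-1}-g)y\rangle. \]
Then $Q$ is a nondegenerate symmetric form, and $(g^{-1}-1)(g-1)=2-g-g^{-1}=d$ on $T$.

Let $\cH=\Hom_{\rm cont}(\Omega_0,T)$. Evaluation on $\Omega_0$ shows that nonzero elements of $\cH$ and of $\cH\otimes\cH$ have finite $\ell$-adic valuation, and that valuations add on pure tensors. Kummer theory gives a map $\delta:E(K^{\rm ab})\otimes\cO\to\cH$ that kills torsion.

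\begin{lem}\label{inj}
Let $L/K$ be a finite abelian extension.
\begin{itemize}
\item[(a)] The restriction map $H^1(L,V)\to\cH\otimes k$ is injective.
\item[(b)] There is a constant $C$, independent of $L$ and $m$, such that every $P\in E(L)\otimes\cO$ with $\delta(P)\in\ell^m\cH$ satisfies $\ell^CP\in\ell^m(E(L)\otimes\cO)$.
\end{itemize}
\end{lem}

\begin{proof}
The Lie algebra $\mathfrak{sl}_2$ has no cohomology with coefficients in $V$. By \cite{La}, the groups $H^i(\Omega/\Omega_0,T)$ are therefore finite. Hence $H^0$ and $H^1$ of $\Omega/\Omega_0$ vanish on $V$ and have bounded order on $T/\ell^m$. By inflation-restriction, $H^1(G_L/\Omega_0,V)=0$ and $H^1(G_L/\Omega_0,T/\ell^m)$ has bounded exponent. These groups are the kernels of restriction to $\Omega_0$.
\end{proof}

\subsection{Quadratic relations between cocycles}

For classes $a\in H^1(K,T_\kappa)$ and $b\in H^1(K,T_{\kappa^{-1}})$, and for $h\in\Omega_0$, put
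\[ \Delta(a,b;h)=Q\bigl(a(h),b(h)\bigr)-Q\bigl(a^\tau(h),b^\tau(h)\bigr). \]
The quadruple $(a(h),b(h),a^\tau(h),b^\tau(h))$ is additive in $h$. Conjugating $h$ by $\sigma\in G_K$ transforms it by
\begin{equation}\label{diag}
\sigma\otimes\diag(\lambda,\lambda^{-1},\mu,\mu^{-1}),
\end{equation}
where $\lambda=\kappa(\sigma)^{-1}$ and $\mu=\kappa^\tau(\sigma)^{-1}$. The next lemma restricts the cases in which $\Delta$ can vanish identically.

\begin{lem}\label{quad}
Let $B=k[t]/(t^e)$, and let $W\subset(V\otimes B)^4$ be an additive subgroup stable under $\Omega$. Assume that neither of the coordinates $w_1,w_2$ vanishes identically modulo $t$ on $W$.
\begin{itemize}
\item[(a)] $Q(w_1,w_2)$ does not vanish identically on $W$.
\end{itemize}
Assume also that $Q(w_1,w_2)=Q(w_3,w_4)$ on $W$, and that $W$ is stable under a map \eqref{diag} with $\sigma\in GL(V)$ and $\lambda,\mu\in B^\times$. Then:
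\begin{itemize}
\item[(b)] $\lambda+\lambda^{-1}=\mu+\mu^{-1}$;
\item[(c)] if $\mu=\lambda^{-1}\ne\lambda$, then $w_1$ is a constant multiple of $w_4$ modulo $t$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\Omega$ spans $\mathrm{End}(V)$, the $B$-span of $W$ is $V\otimes W_0$ for a submodule $W_0\subset B^4$. By polarization, a quadratic form that vanishes on $W$ vanishes on this span. As $W_0$ is not the union of two proper subspaces, it contains an element $x$ with $x_1,x_2\in B^\times$. This proves (a).

Under the further assumptions, $W_0$ is totally isotropic for $x_1x_2-x_3x_4$ and is stable under $\Lambda=\diag(\lambda,\lambda^{-1},\mu,\mu^{-1})$. Pairing $x$ with $\Lambda x$ gives $(\lambda+\lambda^{-1})x_1x_2=(\mu+\mu^{-1})x_3x_4$, which proves (b). In case (c), pair $x$ with $(\Lambda-\lambda^{-1})y$ for any $y\in W_0$. We get $(\lambda-\lambda^{-1})(y_1x_2-x_3y_4)=0$, so $y_1\equiv(x_3/x_2)y_4\pmod t$.
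\end{proof}

\section{Preliminary choices and reductions}

\subsection{A restatement in terms of Frobenius}\label{frob}

Let $\psi$ be a ring class character and put $\mathcal V_\psi=H^1(\bar Y,j_*V_\psi)$. The groups $H^0$ and $H^2$ vanish, so
\[ L(E/K,\psi,s)=\det(1-q^{1-s}\varphi\mid\mathcal V_\psi). \]
An elliptic curve over a local field has finite torsion. By local duality and the Euler characteristic formula, it follows that $H^i(K_x,V_\psi)=0$ for all $x$ and $i$. Thus Frobenius has no eigenvalue $1$ on the cohomology of any inertia group. Consequently, removing points from $Y$, with or without a support condition, does not change the generalized $1$-eigenspace of $\varphi$. It also follows that $\Sel^\psi=\ker(1-\varphi\mid\mathcal V_\psi)$. So $s_\psi$ is the number of Jordan blocks with eigenvalue $1$, and $r_\psi$ is the sum of their sizes.

On Kummer classes of points, the cup product $\mathcal V_\psi\times\mathcal V_{\psi^{-1}}\to\bar\Q_\ell$ is the N\'eron--Tate pairing relative to $K$ divided by $\log q$, up to a universal sign (\cite{Ta}, \cite{Sc}). To see that no factor depending on $\psi$ occurs, note that both pairings are multiplied by the same number on passing to a field that trivializes $\psi$.

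\begin{lem}\label{parity}
$r_\psi\equiv s_\psi\pmod 2$. The same holds for the analytic rank and the Selmer corank of $E_{/F}$.
\end{lem}

\begin{proof}
The representation $\mathrm{Ind}_K^F\psi$ is orthogonal. So the $H^1$ of $V\otimes\mathrm{Ind}_K^F\psi$ over $\bar{\mathcal C}$ has a nondegenerate symmetric form preserved by Frobenius, as does the $H^1$ of $V$. On the generalized $1$-eigenspace the logarithm of Frobenius is skew-adjoint, and hence has even rank.
\end{proof}

In Theorem \ref{converse} we may therefore assume that $r_\chi$ is odd, and we do so until the end of Section \ref{sechigher}. Let $\Sigma$ be the set of places of $F$ at which the local root number of $(E_{/K},\chi)$ is $-1$. It has odd cardinality. By the theorem of Tunnell and Saito, its members are bad for $E$ and nonsplit in $K$. Fix $\infty\in\Sigma$. In the Drinfeld setting $\Sigma=\{\infty\}$, so $r_\chi$ is automatically odd. Choose $S$ as in the introduction.

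\subsection{Free cohomology modules}

Let $U=U_\m$ be the complement in $Y$ of the places above $S$ and $\m$. It is open in the two affine curves $U^+=U\cup\{\infty\}$ and $U^-=Y-\{\infty\}$. For a character $\kappa:\pi_1(U)\to B^\times$ put
\[ N_\m(\kappa)=H^1(\bar U^+,j_!T_\kappa),\qquad N'_\m(\kappa)=H^1(\bar U^-,j_!T_{\kappa^{-1}}). \]
In both cases $H^0$ and $H^2$ vanish, also over the residue field of $B$. Hence these modules are free of finite rank and commute with change of $B$. They are dual to each other by Poincar\'e duality. We write their elements as columns and rows, respectively, and put $M=1-\varphi$ on $N_\m(\kappa)$.

The right kernel of $M$ is $H^1(U^+,j_!T_\kappa)$, and its left kernel is $H^1(U^-,j_!T_{\kappa^{-1}})$. Restriction to $\Omega_0$ maps $N_\m(\kappa)$ and $N'_\m(\kappa)$ to $\Hom(\Omega_0,T\otimes B)$.

If we remove the places above a further product $\m'$ of split places, we get an exact residue sequence
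\begin{equation}\label{res}
0\to N_\m(\kappa)\to N_{\m\m'}(\kappa)\to N''\to0 .
\end{equation}
Here $N''$ is the sum of the stalks of $T_\kappa(-1)$ at the geometric points removed. The operator $M''=1-\varphi$ on $N''$ has determinant $\prod_{v\mid\m'}\cE_v(\kappa)$, where
\[ \cE_v(\kappa)=\prod_{x\mid v}\bigl(1-a_v\kappa(\Fr_x)+q_v\kappa(\Fr_x)^2\bigr). \]
Write the operator on the middle term as $\tilde M=\left(\begin{smallmatrix}M&M'\\0&M''\end{smallmatrix}\right)$. If $bM=0$, then
\begin{equation}\label{lift}
\tilde b=\bigl(\det M''\cdot b,\ -bM'\adj M''\bigr)
\end{equation}
is a lift of $\det M''\cdot b$ with $\tilde b\tilde M=0$. If $\det M=0$ and $c\cdot\adj M=a\otimes b$ for a scalar $c$, the block formula for the adjugate gives
\begin{equation}\label{adjlift}
c\cdot\adj\tilde M=a\otimes\tilde b.
\end{equation}

\section{Heegner points and the adjugate of Frobenius}

\subsection{The Gross--Zagier formula}

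We recall what we need from \cite[\S\S1.2--1.3]{Q}, which is valid in every characteristic. Let $\mathbb B$ be the quaternion algebra over $\A_F$ ramified at $\Sigma$. The maps to $E$ from the Jacobians of the modular curves attached to $(\mathbb B,\infty)$, tensored with $\Q$, form a representation $\pi=\otimes\pi_v$ of $\mathbb B^\times/\A_F^\times$. It is a $\Q$-form of the Jacquet--Langlands transfer of the automorphic representation of $E$.

Evaluation at a CM point gives an $\A_K^\times$-equivariant map $P:\pi\to E(K^{\rm ab})\otimes\Q$. A multiple of any $f\in\pi$ is a morphism from one modular curve to $E$. So the points $P(\pi(y)f)$, for $y\in\mathbb B^\times$, have bounded denominators. Let $P_\psi$ be the $\psi$-component of $P$.

\begin{thm}[Qiu {\cite[Theorem 1.2.1]{Q}}]\label{GZ}
For $f=\otimes f_v\in\pi$ and every ring class character $\psi$,
\[ \langle P_\psi(f),P_{\psi^{-1}}(f)\rangle_{\rm NT}=C_0\,L'(E/K,\psi,1)\prod_v\mathcal I_v(f_v,\psi_v), \]
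where
\[ \mathcal I_v(f_v,\psi_v)=\frac{C_v}{L(1/2,\pi_v,\psi_v)}\int_{K_v^\times/F_v^\times}(\pi_v(x)f_v,f_v)\,\psi_v(x)\,dx. \]
The nonzero constants $C_0$ and $C_v$ do not depend on $f$ or $\psi$, and almost all local factors are $1$.
\end{thm}

By the choice of $\Sigma$ and the theorems of Tunnell, Saito and Waldspurger, $\Hom_{K_v^\times}(\pi_v,\chi_v)$ is a line $\C\lambda_v$, and $\mathcal I_v(f_v,\chi_v)$ is a nonzero constant times $|\lambda_v(f_v)|^2$. Fix $f=\otimes f_v\in\pi$ with all $\lambda_v(f_v)\ne0$, scaled so that the denominators above are $1$. After enlarging $S$, we may assume that for $v\notin S$ the vector $f_v$ is fixed by $GL_2(\cO_v)\supset\cO_{K,v}^\times$. In the Drinfeld setting the following lemma provides $f$, and $S$ need not be enlarged.

\begin{lem}[cf. \cite{GP}]\label{test}
In the Drinfeld setting with $\chi$ primitive, we may choose $f$ with $P(f)=\alpha_\fc$.
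\end{lem}

\begin{proof}
By the Manin--Drinfeld theorem, our normalization of $\pi_E$ agrees up to torsion with that of \cite{Q}. Thus $\alpha_\fc=P(f)$, where $f$ is the new vector for the Eichler order defined by the two lattices. We check that $\lambda_v(f_v)\ne0$.

At $\infty$, both $\pi_v$ and $\chi_v$ are trivial. At $v\mid\n$, the form $\lambda_v$ is the Mellin transform in the Kirillov model. Its value on the new vector is a local $L$-factor, which is nonzero.

At any other $v$, the function $y\mapsto\lambda_v(\pi(y)f_v)$ is a nonzero Hecke eigenfunction on the Bruhat--Tits tree, and it transforms under $K_v^\times$ by $\chi_v$. Say that a vertex has level $j$ if its multiplier ring $\cO_j$ has conductor $v^j$. The group $K_v^\times$ is transitive on each level. Since $\chi$ is primitive, the function vanishes on the levels $j<c=\ord_v\fc$. For $j\ge c$, the neighbours of level $j+1$ of a vertex of level $j$ form one orbit of $\cO_j^\times\subset\ker\chi_v$. If the function vanished on level $c$, the Hecke relation would therefore make it vanish on every level.
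\end{proof}

\subsection{Theta elements}

Choose an open compact subgroup $J$ of $\A_K^\times/\A_F^\times$ that fixes $f$, is killed by $\chi$, is maximal outside $S$, and meets $K^\times/F^\times$ trivially. Let $(\m,\xi)$ be a datum of level $n$. For $v\mid\m$, identify $K_v^\times$ with the diagonal torus. Define $J_\m$ by replacing the units in $J$ by the principal units at these places. The group
\[ \Gamma_\m=\A_K^\times/K^\times\A_F^\times J_\m \]
is an extension of $\Gamma_1$ by the product of the inertia groups $I_v$, $v\mid\m$. Each $I_v$ is cyclic of order $q_v-1$. Let $f_\m$ be obtained from $f$ by replacing $f_v$, for $v\mid\m$, by
\[ f_v^1-f_v,\qquad\text{where}\quad f_v^1=\pi_v\begin{pmatrix}1&\varpi_v^{-1}\\0&1\end{pmatrix}f_v. \]
It is fixed by $J_\m$. Put $R=\cO[t]/((1+t)^{\ell^n}-1)$ and $\kappa=\chi\cdot(1+t)^\xi$. Define elements of $\cH\otimes R$ by
\[ \theta=\sum_{\sigma\in\Gamma_\m}\kappa(\sigma)^{-1}\delta\bigl(\sigma P(f_\m)\bigr),\qquad \theta'=\sum_{\sigma\in\Gamma_\m}\kappa(\sigma)\,\delta\bigl(\sigma P(f_\m)\bigr). \]
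On the cohomological side, let $Z\in\cH\otimes\cH\otimes R$ be the image of $\adj M\in N_\m(\kappa)\otimes_RN'_\m(\kappa)$, and let $z=\tr\adj M\in R$. Finally put
\[ \mathrm N_v=\sum_{\sigma\in I_v}\kappa(\sigma),\qquad u=\prod_{v\mid\m}(q_v-\mathrm N_v)\in1+tR. \]

Every $\cO$-algebra map $R\to\bar\Q_\ell$ turns $\kappa$ into a ring class character $\psi$, and we write $\theta(\psi)$, $Z(\psi)$, etc. for the specializations. Since $\psi$ agrees with $\chi$ at the places of $S$, its root number is $-1$. As $R$ is reduced, it follows that $\det M=0$ in $R$. Call $\psi$ \emph{exceptional} if $s_\psi=1<r_\psi$.

\begin{pro}\label{defect}
There are nonzero $c_1,c_2\in\cO$, independent of the datum, such that
\[ D=c_1\,\theta\otimes\theta'-c_2\,uZ \]
has the following properties.
\begin{itemize}
\item[(a)] $zD=0$.
\item[(b)] If $\psi$ is not exceptional, then $D(\psi)=0$.
\item[(c)] If $\chi$ is exceptional, then $D(\chi)=\prod_{v\mid\m}\cE_v(\chi)\cdot D_1$, where $D_1\ne0$ does not depend on the datum.
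\end{itemize}
\end{pro}

\begin{proof}
We first compute the local period at $v\mid\m$. Let $w\mid v$. In the Kirillov model the invariant Hermitian form is the $L^2$ product on $F_v^\times$. So, up to a constant independent of $\psi$, the period $\mathcal I_v$ of a rational vector with Kirillov function $W$ is
\[ \Bigl|L(1/2,\pi_v\otimes\psi_w)^{-1}\int_{F_v^\times}W(y)\psi_w(y)\,d^\times y\Bigr|^2. \]
For the normalized spherical function and unramified $\psi_w$ this equals $1$. The vector $f_v^1-f_v$ has Kirillov function $(\Psi(y/\varpi_v)-1)\mathbf 1_{\cO_v^\times}(y)$, where $\Psi$ is an unramified additive character. Multiplied by $q_v-1$, its integral is $-q_v$ if $\psi_w$ is unramified, and is a Gauss sum otherwise. With $x=\psi(\Fr_w)$ we obtain
\[ (q_v-1)^2\,\frac{\mathcal I_v(f_v^1-f_v,\psi_v)}{\mathcal I_v(f_v,\chi_v)}=\begin{cases}|q_v-a_vx+x^2|^2=\cE_v(\psi)&\text{if $\psi$ is unramified at $v$,}\\ q_v&\text{otherwise.}\end{cases} \]
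At $v\nmid\m$ the period does not depend on $\psi$. Indeed, either $\psi_v=\chi_v$, or $v$ is split and the spherical computation applies.

Put $\cE_v(\psi)=1$ when $\psi$ is ramified at $v$. Note that $u(\psi)$ is the product of the $q_v$ over these ramified places. Theorem \ref{GZ} and \S\ref{frob} give
\[ \theta(\psi)\cup\theta'(\psi)=C'\,u(\psi)\,L'(E/K,\psi,1)\prod_{v\mid\m}\cE_v(\psi). \]
On the other hand, since $\det M=0$,
\[ z(\psi)=-\frac{d}{dX}\det\bigl(1-X\varphi\mid N_\m(\psi)\bigr)\Big|_{X=1}=C''\,L'(E/K,\psi,1)\prod_{v\mid\m}\cE_v(\psi). \]
Here $C''$ contains the local factors at $S$, which are nonzero and depend only on $\chi$. Thus $C'$ and $C''$ are nonzero and independent of the datum and of $\psi$. Enlarging $k$, write $C'/C''=c_2/c_1$.

Suppose $z(\psi)\ne0$, that is, $r_\psi=1$. Then $\theta(\psi)\otimes\theta'(\psi)$ and $Z(\psi)$ both lie in the line $\Sel^\psi\otimes\Sel^{\psi^{-1}}$, on which the cup product is nonzero. The two formulas give $D(\psi)=0$. This proves (a).

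Suppose $z(\psi)=0$. Then the Heegner point has height zero. The height is positive definite, so $\theta(\psi)=0$ and $D(\psi)=-c_2u(\psi)Z(\psi)$. The adjugate of a singular matrix is nonzero exactly when the corank is one. By Lemma \ref{inj}, $Z(\psi)\ne0$ exactly when $s_\psi=1$. This proves (b). Together with \eqref{adjlift} it also proves (c).
\end{proof}

\section{Variation of Frobenius and auxiliary primes}

Let $B$ be a coefficient ring killed by $\ell^n$, and let $\kappa:\pi_1(U_\m)\to B^\times$ be any character. Let $a\in N_\m(\kappa)$ and $b\in N'_\m(\kappa)$ satisfy $Ma=0$ and $bM=0$. For $\xi:\pi_1(U_\m)\to\Z/\ell^n\Z$, consider the character $\kappa(1+t'\xi)$ with values in $B[t']/(t'^2)$. Write its operator, in some basis, as $M+t'\dot M$, and put
\[ \beta_\xi(a,b)=b\dot Ma. \]
The map $a\mapsto\dot Ma$ from $\ker M$ to $\mathrm{coker}\,M=H^2(U^+,j_!T_\kappa)$ is the connecting map of the deformation. Up to sign, it is therefore cup product with $\xi$. Hence
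\begin{equation}\label{cup}
\beta_\xi(a,b)=\pm\,\xi\cup a\cup b\ \in\ H^3_c(U_\m,B(1))=B .
\end{equation}
This is the usual description of a height pairing as a Bockstein map (cf. \cite[Ch.~11]{Ne}). Transport of structure by $\tau$ gives $\beta_{\xi^\tau}(a^\tau,b^\tau)=\beta_\xi(a,b)$.

\begin{pro}\label{key}
Let $B,\kappa,a,b$ be as above and let $h\in\Omega_0$. There is a datum $(\m',\xi')$ of level $n$, with $\m'$ a product of three places not dividing $\m$, such that:
\begin{itemize}
\item[(a)] $\xi'$ is surjective;
\item[(b)] $\cE_v(\chi)\equiv d^2\pmod{\ell^n}$ and $\cE_v(\kappa)=d^2$ for all $v\mid\m'$;
\item[(c)] the lift $\tilde b\in N'_{\m\m'}(\kappa)$ of $d^6b$ given by \eqref{lift} satisfies
\[ d\cdot\beta_{\xi'}(a,\tilde b)=\pm\,d^6\Delta(a,b;h). \]
\end{itemize}
\end{pro}

\begin{proof}
Put $U=U_\m$ and represent $a$ and $b$ by cocycles on $\pi_1(U)$. At every place outside $U$, one of the two is a coboundary. Since $\Pic(U)=0$, the group $H^2(U,B(1))$ injects into the sum of the local groups at these places. So $a\cup b=\partial\gamma$ for a cochain $\gamma:\pi_1(U)\to B(1)$.

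Take a finite Galois extension $L/F$ that contains $K$, $\boldsymbol\mu_{\ell^n}$ and the $\ell^n$th roots of all units on $U$. Take it so large that $T/\ell^n$, $\chi$, $\kappa$, $a$, $b$, $\gamma$ and their $\tau$-conjugates factor through $\Gal(L/K)$. By \v Cebotarev's theorem, there are distinct places $v_0,v_1,v_2$ outside $S$ and $\m$, and places of $F^s$ above them, whose Frobenius elements on $L$ are $g$, $gh$ and $gh^2$. Let $w_i$ be the induced place of $K$. Each $v_i$ splits in $K$, has $q_{v_i}\equiv1\pmod{\ell^n}$, and satisfies (b).

The $\ell^n$th power residue symbol at $w_i$ kills the units on $U$. As $\Pic(U)=0$, it extends to an idele class character $\eta_i$, with values in $\boldsymbol\mu_{\ell^n}\cong\Z/\ell^n\Z$, that is ramified only at $w_i$ and trivial at all places outside $U$. Put
\[ \m'=v_0v_1v_2,\qquad \eta=\eta_0-2\eta_1+\eta_2,\qquad \xi'=\eta-\eta^\tau. \]
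This is a datum of level $n$. It satisfies (a), because $\xi'$ is already surjective on inertia at $w_0$.

We compute \eqref{cup} on $U_{\m\m'}$. At $x\mid\m'$, the lift $\tilde b$ provides $y_x\in T_{\kappa^{-1}}$ with $\partial y_x=d^6b$ on $G_{K_x}$. The class $a\cup\tilde b\in H^2_c$ has zero image in $H^2$. It is thus, up to sign, the boundary of a family of classes $c_x\in H^1(K_x,B(1))$, and for $x\mid\m'$ we may take
\[ c_x=d^6\gamma+a\cup y_x. \]
By the definition of the trace on $H^3_c$ (\cite[Ch.~II, \S\S2--3]{Mi}),
\[ \beta_{\xi'}(a,\tilde b)=\pm\sum_{x\notin U_{\m\m'}}\inv_x(\xi'\cup c_x). \]
The places outside $U$ contribute nothing, since $\xi'$ is trivial there.

For $x\mid\m'$ the class $c_x$ is unramified, so it pairs trivially with unramified characters. Moreover, $\inv_{w_i}(\eta_i\cup c_{w_i})=\pm c_{w_i}(\Fr_{w_i})$ with a universal sign: on the Kummer class of a unit, both sides are its power residue symbol. Put $\sigma=gh^i$, which acts as $g$ on $T_{\kappa^{\pm1}}$. From $(g-1)y_{w_i}=d^6b(\sigma)$ we get $d\cdot y_{w_i}=d^6(g^{-1}-1)b(\sigma)$. Therefore
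\[ d\cdot c_{w_i}(\Fr_{w_i})=d^6\,\Phi(gh^i),\qquad\text{where}\quad \Phi(\sigma)=d\cdot\gamma(\sigma)+\langle a(\sigma),(1-g)b(\sigma)\rangle. \]
The cocycle relations give
\begin{gather*}
a(gh^i)=a(g)+i\,ga(h),\qquad b(gh^i)=b(g)+i\,gb(h),\\
\gamma(gh^{i+1})-\gamma(gh^i)=\gamma(h)-\langle a(gh^i),gb(h)\rangle.
\end{gather*}
Hence
\begin{align*}
\Phi(g)-2\Phi(gh)+\Phi(gh^2)&=-d\,\langle a(h),b(h)\rangle+2\langle a(h),(1-g)b(h)\rangle\\
&=Q\bigl(a(h),b(h)\bigr).
\end{align*}
So the places $w_i$ contribute $\pm d^6Q(a(h),b(h))$ to $d\cdot\beta_{\xi'}(a,\tilde b)$. By transport of structure, the conjugate places contribute the same expression formed with $a^\tau$, $b^\tau$ and $(\xi')^\tau=-\xi'$. This proves (c).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{converse}}

\begin{proof}[Proof of Theorem \ref{converse}]
If $r_\chi=1$, then $P_\chi(f)\ne0$ by Theorem \ref{GZ}, and so $1\le\dim E(H)^\chi\le s_\chi=1$. It remains to show that $\chi$ is not exceptional. Suppose that it is.

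\smallskip
\emph{Case 1: $\chi^2\ne1$.} Let $B=\cO[\epsilon]/(\epsilon^2)$. Let $\omega=1+\epsilon\deg$, where $\deg:G_K\to\Z_\ell$ comes from the constant field extension. Then $\omega^\tau=\omega$, and twisting by $\omega$ multiplies $\varphi$ by $1+\epsilon$. So for any datum, the operator $M$ attached to $\omega\chi(1+t)^\xi$ has determinant
\begin{equation}\label{detz}
\det\bigl(1-(1+\epsilon)\varphi\bigr)=-\epsilon z .
\end{equation}

Consider $M$ on $N_1(\omega\chi)$. Its determinant is zero because $r_\chi>1$. Its reduction modulo $\epsilon$ has corank one because $s_\chi=1$. Over $k[\epsilon]/(\epsilon^2)$ it is thus equivalent to $\diag(1,\dots,1,0)$. Hence $\ell^c\adj M=a\otimes b$ for some $c\geq0$, where $a$ and $b$ are integral, are nonzero modulo $\epsilon$, and satisfy $Ma=0$ and $bM=0$.

Fix $h\in\Omega_0$. For each $n$, let $(\m',\xi')$ be the datum that Proposition \ref{key} attaches to $h$ and to the reductions of $a,b$ modulo $\ell^n$. For this datum we have $z(\chi)=0$, so $z\equiv z_1t\pmod{\ell^n,t^2}$ for some $z_1\in\cO$. The coefficient of $t$ in the identity $zD=0$ gives, by Proposition \ref{defect},
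\[ z_1d^6D_1\equiv0\pmod{\ell^n}. \]
Since $D_1\ne0$, it follows that $z_1\to0$ as $n\to\infty$.

On the other hand, the coefficient of $t$ in $\det(\tilde M+t\dot M)$ is $\tr(\adj\tilde M\cdot\dot M)$. By \eqref{detz} and \eqref{adjlift}, this gives $-\ell^c\epsilon z_1\equiv\beta_{\xi'}(a,\tilde b)$. Proposition \ref{key}(c) now yields
\[ d^6\Delta(a,b;h)\equiv\pm\,d\,\ell^c\epsilon z_1\pmod{\ell^n}. \]
The left side does not depend on $n$. Thus $\Delta(a,b;h)=0$ for every $h\in\Omega_0$.

Apply Lemma \ref{quad}(b) to the group of quadruples $(a(h),b(h),a^\tau(h),b^\tau(h))$. Its nonvanishing hypothesis holds by Lemma \ref{inj}. We obtain
\[ \omega\chi+\omega^{-1}\chi^{-1}=\omega\chi^{-1}+\omega^{-1}\chi . \]
In other words, $(\chi(\sigma)-\chi(\sigma)^{-1})\deg\sigma=0$ for all $\sigma\in G_K$. Then $G_K$ is the union of its two proper subgroups $\ker\chi^2$ and $\ker\deg$, which is impossible.

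\smallskip
\emph{Case 2: $\chi^2=1$.} Take a datum of level $n$ satisfying (a) and (b) of Proposition \ref{key}. Case 1 applies to every ring class character, so no specialization $\psi$ with $\psi^2\ne1$ is exceptional. View $D$ as a function on $\Z/\ell^n\Z$ with values in $\cH\otimes\cH$. By Proposition \ref{defect}(b), its Fourier transform is supported on the characters of order at most two. So $D$ is invariant under translation by $2\Z/\ell^n\Z$, and $D(\chi)$ is divisible by $\ell^{n-1}$. For large $n$ this contradicts $D(\chi)\equiv d^6D_1\pmod{\ell^n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $r_\chi$ is odd. By Theorem \ref{GZ} and Lemma \ref{test}, $\alpha_\chi\ne0$ if and only if $r_\chi=1$. This implies $s_\chi=1$ by \S\ref{frob}, and Theorem \ref{converse} gives the converse.
\end{proof}

Since exceptional characters do not exist, Proposition \ref{defect}(b) refines the Gross--Zagier formula to an identity of tensors.

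\begin{cor}\label{tensor}
For every datum, $c_1\,\theta\otimes\theta'=c_2\,uZ$ in $\cH\otimes\cH\otimes R$.
\end{cor}

\section{Proof of Theorem \ref{higher}}\label{sechigher}

We work in the Drinfeld setting, with $f$ as in Lemma \ref{test}, and write $s=s_\chi$. This number is odd. When $\chi^2=1$, we normalize the sign of the involution so that $s^+>s^-$, and write $\Sel^\pm$ for its eigenspaces. Put
\[ \nu_0=(s-1)/2\quad\text{if }\chi^2\ne1,\qquad\qquad \nu_0=s^+-1\quad\text{if }\chi^2=1. \]
We have to show that $\nu_\chi=\nu_0$.

Fix a nonprincipal ultrafilter on the positive integers, and take all limits along it. A \emph{sequence} is a choice of a datum $(\m_n,\xi_n)$ of level $n$ for every $n$. The coefficient of $t^j$ in an element of $\cH\otimes R$ is well defined modulo $\ell^{n-O_j(1)}$. For a given sequence, let $\ord\theta$ be the least $j$ for which the coefficient of $t^j$ in $\theta$ does not tend to zero, and call this the leading coefficient. We use the same terms for $\theta'$ and $Z$.

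\begin{lem}\label{orders}
The number $\nu_\chi$ is the minimum of $\ord\theta$ over all sequences, and $2\ord\theta=\ord Z$ for each sequence. Let $j=\ord\theta$ be finite. Up to nonzero constants and terms tending to zero, the leading coefficients of $\theta$ and $\theta'$ are $\delta(\alpha^{(j)})$ and $\delta(\alpha^{(j)})^\tau$.
\end{lem}

\begin{proof}
Expand $f_\m$ by multiplying out the differences $f_v^1-f_v$. The term containing all the $f_v^1$ gives a Galois conjugate of $\alpha_{\fc\m}$. Every other term is fixed by some $I_v$, so it contributes a multiple of $\mathrm N_v$ to $\theta$ and to $\theta'$. Since $\ell^n$ divides $|I_v|$, each coefficient of $\mathrm N_v$ tends to zero, uniformly in $v$. Also, the ratio $[H_{\fc\m}:K]/|\Gamma_\m|$ is constant. We may therefore replace $\theta$ by
\[ \sum_{\sigma\in\Gal(H_{\fc\m}/K)}\chi(\sigma)^{-1}(1+t)^{-\xi(\sigma)}\delta(\sigma\alpha_{\fc\m}), \]
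and similarly for $\theta'$. The coefficient of $t^j$ in $(1+t)^{-\xi}$ is a polynomial of degree $j$ in $\xi$. With Lemma \ref{inj}(b), this gives the assertions on $\nu_\chi$ and on $\theta$.

Modulo torsion, $\tau\alpha_{\fc\m}$ is $\pm$ a Galois conjugate of $\alpha_{\fc\m}$ (\cite[Theorem 4.8.6]{Br}). So, after these replacements, $\theta'$ is a unit times $\theta^\tau$. Finally, $\ord$ is additive on tensor products, and Corollary \ref{tensor} gives $\ord Z=2\ord\theta$.
\end{proof}

\subsection{The lower bound}

\begin{pro}\label{lower}
Every sequence has $\ord Z\ge2\nu_0$.
\end{pro}

\begin{proof}
The two kernels of $M\bmod t$ are direct summands of rank $s$. In a suitable basis, $s$ columns of $M$ are therefore divisible by $t$. So $t^{s-1}$ divides $\adj M$, which settles the case $\chi^2\neq1$.

If $\chi^2=1$, the $+$ parts of the two kernels are direct summands of rank $s^+$. For $a$ and $b$ in them we have $\beta_\xi(a,b)=\beta_{-\xi}(a,b)$, so $2\beta_\xi(a,b)\equiv0\pmod{\ell^n}$. In suitable bases of source and target, $s^+$ rows and $s^+$ columns are thus divisible by $t$, and their common entries lie in $(t^2,\ell^{n-1})$. Every entry of $\adj M$ is a minor involving at least $s^+-1$ of these rows and at least $s^+-1$ of these columns. It therefore lies in $(t^{2s^+-2},\ell^{n-1})$.
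\end{proof}

\subsection{Limit matrices and their variations}

Call a sequence \emph{good} if $\prod_{v\mid\m_n}\cE_v(\chi)$ does not tend to zero and $\xi_n$ does not tend uniformly to zero. Good sequences exist by Proposition \ref{key}.

For a good sequence, \eqref{res} shows that the cokernel of $M\bmod t$ has rank $s$ and torsion of bounded order. After row and column operations over the local ring $R$, the matrix $M$ is thus the direct sum of an identity matrix and a matrix of bounded size. By compactness, the latter has a limit $\mathsf M(t)$ over $\cO[[t]]$, and $\det\mathsf M=0$.

The nonzero elementary divisors of $M\bmod t$ have bounded valuation. Hence $\mathsf M(0)$ has corank $s$, and its kernels are the limits of those of $M\bmod t$. By \eqref{res}, these inject with bounded index into the kernels for $\m=1$. So the right and left kernels of $\mathsf M(0)$ over $k$ are identified with $\Sel^\chi$ and $\Sel^{\chi^{-1}}$, compatibly with the maps to $\cH\otimes k$.

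Over $k[[t]]$, the matrix $\mathsf M$ is equivalent to the sum of an identity matrix and
\[ \diag(t^{e_1},\dots,t^{e_s}),\qquad 1\le e_1\le\dots\le e_s=\infty. \]
Let $a_i$ and $b_i$ be the corresponding basis columns and rows. The $a_i(0)$ form a basis of $\Sel^\chi$, and the $b_i(0)$ form a basis of $\Sel^{\chi^{-1}}$. The adjugate of $\mathsf M$ is a unit times $t^{e_1+\dots+e_{s-1}}a_s\otimes b_s$. Therefore
\begin{equation}\label{sum}
\ord Z=e_1+\dots+e_{s-1}.
\end{equation}
Suppose that this is finite. By Corollary \ref{tensor}, the leading coefficients of $\theta$ and $\theta'$ converge to nonzero multiples of $a_s(0)$ and $b_s(0)$. By Lemma \ref{orders}, $b_s(0)$ is then proportional to $a_s(0)^\tau$.

Now let $(\m'_n,\xi'_n)$ be a second good sequence, with $\m'_n$ prime to $\m_n$. The same construction, applied to $\chi(1+t)^{\xi_n}(1+t')^{\xi_n'}$ on $U_{\m_n\m'_n}$, gives a limit matrix $\tilde{\mathsf M}(t,t')$. The inclusions \eqref{res} give in the limit a map of two-term complexes from $\mathsf M(t)$ to $\tilde{\mathsf M}(t,0)$. At $t=0$ the cones have cohomology of bounded order, so this map is a quasi-isomorphism over $k[[t]]$. After eliminating the unit pivots, we may thus write
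\[ \tilde{\mathsf M}(t,t')=\diag(t^{e_1},\dots,t^{e_s})+t'\dot{\mathsf M}(t)+O(t'^2). \]
For all integers $m$ with at most one exception, the sequence $(\m_n\m'_n,\xi_n+m\xi'_n)$ is good. Its matrix is $\mathsf M_m=\tilde{\mathsf M}(t,(1+t)^m-1)$. As an identity over $k[m][[t]]$,
\begin{equation}\label{pert}
t^{-1}\mathsf M_m=\diag(t^{e_i-1})+mX+O(m^2),\qquad X=\frac{\log(1+t)}t\,\dot{\mathsf M}.
\end{equation}
We call the matrices $X$ obtained in this way the \emph{variations} of the first sequence.

\begin{lem}\label{var}
Let $e\in\{1,2\}$. Let $a,b$ be vectors over $k[t]/(t^e)$ with $a(0)\ne0$, $\mathsf Ma=0$ and $b\mathsf M=0$. Suppose that $bXa=0$ for every variation $X$.
\begin{itemize}
\item[(a)] If $e=1$ and $\chi^2\ne1$, or if $e=2$ and $\chi^2=1$, then $b(0)$ is a multiple of $a(0)^\tau$.
\item[(b)] If $e=1$, $\chi^2=1$ and $a\in\Sel^\pm$, then $b\in\Sel^\pm$ with the same sign.
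\end{itemize}
\end{lem}

\begin{proof}
After scaling, $a$ and $b$ give right and left kernel vectors $a^{(n)}$ and $b^{(n)}$ of the matrices $M$ over $\cO[t]/(\ell^{n'},t^e)$, where $n'\le n$ and $n'\to\infty$. Given any elements $h_n\in\Omega_0$, Proposition \ref{key} produces a second good sequence, for which
\[ d\cdot b\dot{\mathsf M}a=\pm\lim\Delta(a^{(n)},b^{(n)};h_n). \]
By hypothesis this limit is zero.

Let $W$ be the group of all limits of the quadruples
\[ \bigl(a^{(n)}(h_n),\,b^{(n)}(h_n),\,a^{(n)\tau}(h_n),\,b^{(n)\tau}(h_n)\bigr). \]
It is stable under $\Omega$, and under the limit of the maps \eqref{diag} for any sequence $\sigma_n\in G_K$. In these maps $\mu=\lambda^{-1}$. Modulo $t$, constant sequences $h_n=h$ give the values of $a(0)$, $b(0)$ and their $\tau$-conjugates.

In (a) we may assume $b(0)\ne0$. We can also arrange $\lambda\ne\lambda^{-1}$: in the first case take $\chi(\sigma_n)^2\ne1$, and in the second take $\lim\xi_n(\sigma_n)\ne0$. Lemma \ref{quad}(c) then gives the claim.

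In (b) we have $Q\bigl(a(h),(b\mp b^\tau)(h)\bigr)=0$ for all $h$. By Lemma \ref{quad}(a), $b\mp b^\tau=0$.
\end{proof}

\subsection{The upper bound}

Let $n_j$ be the number of indices with $e_i=j$. Call a good sequence \emph{maximal} if $(n_1,n_2)$ is maximal in lexicographic order. Fix such a sequence. We claim that every variation satisfies
\begin{equation}\label{vanish}
X_{ij}\equiv0\pmod{t^e}\qquad\text{whenever }e\in\{1,2\}\text{ and }e_i,e_j>e.
\end{equation}

By maximality, the matrix \eqref{pert} has rank at most $n_1$ at $t=0$ for almost all integers $m$, and hence identically in $m$. If $e_i,e_j>1$, it has a minor of size $n_1+1$ equal at $t=0$ to $mX_{ij}(0)+O(m^2)$. This proves the case $e=1$.

Next, eliminate the $n_1$ unit pivots of \eqref{pert} over $k[m]_{(m)}[[t]]$. The remaining block changes by $O(m^2)$, and by the rank bound it is now divisible by $t$. Divide it by $t$ and put $t=0$. By maximality the resulting matrix has rank at most $n_2$. The same argument with minors proves the case $e=2$.

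\smallskip
\emph{Case 1: $\chi^2\ne1$.} Suppose that $s>1$ and $e_{s-1}>1$. By \eqref{vanish} and Lemma \ref{var}(a), both $b_{s-1}(0)$ and $b_s(0)$ are multiples of $a_s(0)^\tau$. This is impossible, as they are linearly independent. So $e_i=1$ for all $i<s$, and \eqref{sum} gives $\ord Z=s-1$.

\smallskip
\emph{Case 2: $\chi^2=1$.} The same argument with $e=2$ shows that $e_i\le2$ for all $i<s$. The linear term of $\mathsf M$ defines a pairing $\beta=\lim\beta_{\xi_n}$ of rank $n_1$ on $\Sel^\chi\times\Sel^\chi$. It satisfies $\beta(a^\tau,b^\tau)=-\beta(a,b)$. So it vanishes on $\Sel^+\times\Sel^+$ and on $\Sel^-\times\Sel^-$, and its two kernels are stable under $\tau$.

Since $s^+>s^-$, both kernels meet $\Sel^+$ nontrivially. By \eqref{vanish} and Lemma \ref{var}(b), neither of them meets $\Sel^-$ nontrivially. Hence both kernels lie in $\Sel^+$, and $n_1=2s^-$. Now \eqref{sum} gives
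\[ \ord Z=2(s-1)-2s^-=2s^+-2. \]

In both cases $\ord Z=2\nu_0$. Together with Lemma \ref{orders} and Proposition \ref{lower}, this proves that $\nu_\chi=\nu_0$.

\subsection{Generators of the Selmer group}

For a maximal sequence, $\delta(\alpha^{(\nu_\chi)})$ converges to a nonzero multiple of $a_s(0)$. If $\chi^2=1$, this vector lies in a kernel of $\beta$, and so in $\Sel^+$. Let $\rho$ be a linear form on $\Sel^\chi$ that kills all these limits. We show that $\rho=0$ if $\chi^2\ne1$, and that $\rho$ kills $\Sel^+$ if $\chi^2=1$.

Fix a maximal sequence and a variation $X$. For almost all integers $m$, the perturbed sequence is again maximal. By the eliminations above, the kernel of $\mathsf M_m$ has a generator over $k[m]_{(m)}[[t]]$ with $a_s$-coordinate $1$. By \eqref{pert}, this generator is
\[ a_s-m\sum_{i<s}t^{1-e_i}X_{is}\,a_i+O(m^2). \]
Its value at $t=0$ is killed by $\rho$, identically in $m$. Let $e=1$ if $\chi^2\ne1$ and $e=2$ otherwise, and put
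\[ b=\sum_{i<s}\rho(a_i(0))\,t^{e-e_i}\,b_i. \]
Then $b\mathsf M\equiv0\pmod{t^e}$, and the coefficient of $m$ above shows that $bXa_s\equiv0\pmod{t^e}$ for every $X$. By Lemma \ref{var}(a), $b(0)$ is a multiple of $a_s(0)^\tau$, that is, of $b_s(0)$. Hence $b(0)=0$.

If $\chi^2\ne1$, this says that $\rho=0$. If $\chi^2=1$, it says that $b=tb'$ with $\rho=\beta(\,\cdot\,,b'(0))$, and $b'Xa_s\equiv0\pmod t$ for every $X$. Lemma \ref{var}(b) gives $b'(0)\in\Sel^+$, so $\rho$ kills $\Sel^+$. This completes the proof of Theorem \ref{higher}. \qed

\section{The trivial character and consequences}

To pass from $K$ to $F$ we need a nonvanishing quadratic twist. Ulmer \cite{U} obtained such twists for $p>3$ by extending the constant field. We follow his strategy, using Katz's method of moments to cover all characteristics. In this section $\F_q$ is the constant field of $F$, and $F_m=F\F_{q^m}$.

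\begin{pro}\label{twist}
Let $E_{/F}$ be non-isotrivial with root number $-1$. For every sufficiently large prime $m$, there is a separable quadratic extension $K/F_m$ such that the twist $E^K$ satisfies $L(E^K/F_m,1)\ne0$.
\end{pro}

\begin{proof}
Let $\infty$ be a pole of $j(E)$. Choose a separable quadratic extension $K_0/F$ in which $\infty$ does not split, over which $E$ has split multiplicative reduction at $\infty$, and in which all other bad places split. Then $E_{/K_0}$ has root number $-1$. Write $K_0$ as $y^2=x_0$, or as $y^2+y=x_0$ if $p=2$.

Let $\mathfrak a$ be an effective divisor with large multiplicity at each bad place. Let $\mathfrak b$ be a reduced divisor of much larger degree, disjoint from $\mathfrak a$ and from the poles of $x_0$. Let $\mathbb X$ be the affine space $x_0+H^0(\mathcal C,\cO_{\mathcal C}(\mathfrak b-\mathfrak a))$. If $m$ is a large prime, every $x\in\mathbb X(\F_{q^m})$ defines a quadratic extension of $F_m$ with the same local properties as $K_0$. Since $m$ is odd, $E_{/F_m}$ has root number $-1$. So the corresponding twist $E^x$ has root number $+1$.

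Over a dense open subset $\mathbb X^\circ$, the spaces $H^1(\bar{\mathcal C},j_*V_\ell(E^x))$ form an orthogonal lisse sheaf, pure of weight zero. Its rank is at least $5$, because $E^x$ has additive reduction along $\mathfrak b$. For any $m$, the trace of Frobenius at $x\in\mathbb X^\circ(\F_{q^m})$ is
\[ -q^{-m}\sum_v a_v\,\eta_x(v)+O(q^{-m/2}). \]
Here $v$ runs over the points of $\mathcal C(\F_{q^m})$ away from $\mathfrak a$, $\mathfrak b$ and the poles of $x_0$, and $\eta_x(v)\in\{0,\pm1\}$ is the quadratic symbol of $x(v)$.

By Riemann--Roch, the values $x(v)$ at any eight points are independent and uniform as $x$ runs over $\mathbb X(\F_{q^m})$. Each $\eta_x(v)$ is symmetrically distributed. So the mean of the eighth power of the main term is at most $105\,(q^{-2m}\sum a_v^2)^4$. This tends to $105$, because $V$ is geometrically irreducible.

By \cite[\S1.20]{Ka}, the geometric monodromy group therefore has at most $105$ independent invariants in the eighth tensor power. This is the number for the full orthogonal group. By \cite[Theorem 1.4]{GT}, a reductive subgroup of an orthogonal group of dimension at least $5$ with this property contains $SO$.

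By Deligne's equidistribution theorem \cite[\S3.5]{De}, the Frobenius classes over $\F_{q^m}$, for large primes $m$, equidistribute in a coset of the monodromy group. They all satisfy $\det(-\varphi)=1$, so this coset is $-SO$. The function $\det(1-\varphi)$ does not vanish identically on it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bsd}]
By Kato--Trihan \cite{KT}, the full conjecture holds as soon as the $\ell$-primary part of the Shafarevich--Tate group is finite. This finiteness descends along finite separable extensions. It is clear in corank zero, and it follows from \cite{Mi2} for isotrivial curves.

Let then $E$ be non-isotrivial of corank one. Its root number is $-1$ by Lemma \ref{parity}. Choose a large prime $m$ such that no eigenvalue of Frobenius on $H^1(\bar{\mathcal C},j_*V)$ is a primitive $m$th root of unity. The Selmer corank over $F_m$ is then still one, and so is the corank over the field $K$ of Proposition \ref{twist}. By Theorem \ref{converse} with $\chi=1$, the group $E(K)$ has rank one. Hence the $\ell$-primary part of the Shafarevich--Tate group of $E_{/K}$ is finite.
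\end{proof}

The hypothesis of Corollary \ref{bsd} holds whenever $|\Sel_\ell(E/F)|\le\ell$, so it combines with counting results. For $p\ne3$, de Jong \cite{dJ} showed that the average size of $\Sel_3$, over elliptic curves over $\F_q(t)$ ordered by height, is at most $4+\varepsilon(q)$, where $\varepsilon(q)\to0$ as $q\to\infty$. A curve of corank at least two has $|\Sel_3|\ge9$. So the full conjecture holds for a set of these curves of lower density at least $(5-\varepsilon(q))/8$.

\section{Final remarks}\label{final}

The literal converse of Vigni's theorem would say that $\dim E(H)^\chi=1$ implies $\alpha_\chi\ne0$ for primitive $\chi$. We have not proved this. By Theorem \ref{main}, it is equivalent to the equality $\dim E(H)^\chi=s_\chi$ for such characters, which is a finiteness statement for the $\chi$-part of the Shafarevich--Tate group. In the same way, Theorem \ref{higher} gives
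\[ \dim E(H)^\chi\le2\nu_\chi+1 \]
in every rank, but for $\nu_\chi>0$ we do not know that the Selmer classes it constructs come from points. Nor do we prove $s_\chi=r_\chi$ when $s_\chi\ge2$: our argument uses positivity of heights only through the first derivative of the $L$-function.

Finally, the condition $\ell\ne p$ is essential to the method. Characters of $p$-power order are wildly ramified wherever they ramify, so the auxiliary primes of Proposition \ref{key} have no direct analogue for $\ell=p$.

\end{document}
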